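\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,mathtools,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\divisor}{div}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathfrak M}
\newcommand{\m}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newcommand{\pD}{{}^{\mathrm p}\!D}
\newcommand{\hV}{\widehat V}
\newcommand{\hZ}{\widehat Z}
\newcommand{\tY}{\widetilde Y}

\title{The asymptotic in Waring's problem over function fields in $d+2$ variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

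\begin{document}
\maketitle

\begin{abstract}
We establish the Hardy--Littlewood formula, with a power saving, for the representations of any non-zero element of $\F_q[T]$ as a sum of $n\ge d+2$ $d$th powers. The characteristic must be large in terms of $d$ and $n$, and the solutions on one fixed hypersurface are discarded. The same holds for every nonsingular form of degree $d$ over $\F_q$. The error term is uniform in $q$, and in this form the theorem is false for $n=d+1$.

To pass the square-root barrier at $n=2d$, we bound the cohomology of all the minor arcs together. The main tools are a weighted degeneration of the equation and Artin's vanishing theorem.
\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Hardy--Littlewood formula for sums of $n$ $d$th powers of integers is expected to hold as soon as $n$ is slightly larger than $d$. It is known only for $n$ of order $d^2$ \cite{Bourgain,Wooley}. A typical Weyl sum is as large as the square root of its length, so even optimal bounds for the individual sums would reach no further than $n>2d$.

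Over $\F_q[T]$, the problem was treated by analytic methods by Kubota \cite{Kubota}, Liu and Wooley \cite{LiuWooley}, and Yamagishi \cite{Yamagishi}, and for seven cubes by Glas and Hochfilzer \cite{GH}. Sawin \cite{SawinWaring}, following Pugin \cite{Pugin}, bounded the Weyl sums through their singular loci and reached about $4d$ variables when $q$ and the characteristic are large. Hase-Liu \cite{HLWaring} refined this to $n>2d$, the limit just described, and treated general smooth hypersurfaces in $n>2d(d-1)$ variables \cite{HLBirch}.

Below $2d$ variables, some solutions have to be set aside. If $\zeta^d=-1$, the terms $b^d$ and $(\zeta b)^d$ cancel, and for $n\le 2d-3$ such pairs already give more representations of $1$ than the formula predicts. Related examples for $n\le 2d$ are given in \cite{HLWaring}. As in Manin's conjecture, the remedy is to count solutions outside a proper closed subset.

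Let $p$ be the characteristic of $\F_q$, and let $P_j=H^0(\P^1,\O(j\infty))$ be the space of polynomials of degree at most $j$. Let $F\in\F_q[x_1,\ldots,x_n]$ be a nonsingular form of degree $d$, such as $x_1^d+\cdots+x_n^d$. Given another form $G$ and $f\in P_{de}$, put
\[N^G_e(f)=\#\{x\in P_e^n\colon F(x)=f,\ G(x)\text{ is not the zero polynomial}\}.\]
For a closed point $v$ of $\P^1$, write $q_v=q^{\deg v}$ and
\[\ell_v(f)=\lim_{m\to\infty}q_v^{-m(n-1)}\#\{x\in H^0(m[v],\O(e\infty))^n\colon F(x)=f\rvert_{m[v]}\}.\]
Let $\mathfrak S_e(f)=\prod_v\ell_v(f)$, where the product includes $v=\infty$.

\begin{thm}\label{thm:main}
Fix $d\ge3$ and $n\ge d+2$. There are $C,\theta>0$, depending only on $d$ and $n$, with the following property. If $p>C$ and $F$ is a nonsingular form of degree $d$ in $n$ variables over $\F_q$, then there is a non-zero form $G$ over $\F_q$, of degree at most $C$, such that
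\begin{equation}\label{eq:main}
\left|\frac{N_e^G(f)}{q^{e(n-d)+n-1}}-\mathfrak S_e(f)\right|\le C^eq^{-\theta e}
\end{equation}
for every $e\ge C$ and every non-zero $f\in P_{de}$. Moreover, $|\mathfrak S_e(f)-1|\le Cq^{-1/2}$.
\end{thm}

Since $q\ge p$, this is an asymptotic with a power saving over every fixed field of large enough characteristic. Taking $e=\lceil(\deg f)/d\rceil$ gives a bound in the strict Waring problem.

\begin{cor}
Let $d\ge3$, and let $p$ be large in terms of $d$. Every $f\in\F_q[T]$ of sufficiently large degree is a sum of $d+2$ $d$th powers of polynomials of degree at most $\lceil(\deg f)/d\rceil$.
\end{cor}

For large $p$ and $q$, the previous bound was $2d+1$ \cite{HLWaring}. The number of variables in Theorem \ref{thm:main} cannot be lowered.

\begin{prop}\label{prop:sharp}
Let $d\ge3$, $n=d+1$, and $F=x_1^d+\cdots+x_n^d$. Let $p$ be large in terms of $d$, and fix $e\ge2$. For each power $q$ of $p$, let $G$ be a non-zero form over $\F_q$, of degree bounded independently of $q$. Then
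\[\limsup_{q\to\infty}\frac{N_e^G(1)}{q^{e(n-d)+n-1}}\ge2\quad\text{and}\quad\lim_{q\to\infty}\mathfrak S_e(1)=1.\]
In particular, \eqref{eq:main} fails for every choice of $C$ and $\theta$.
\end{prop}

The excess comes from the lines on $F=1$, which lie in no proper closed subset. We do not decide whether every polynomial of large degree is a strict sum of $d+1$ $d$th powers. We also do not make $C$ or $G$ explicit.

The threshold $d+2$ arises as follows. We fix general leading coefficients for $x$ and rescale $T$, so that $F(x)=f$ degenerates to $F(x)=T^{de}$. Apart from a set of large codimension, the limit is singular only where all the $x_i$ vanish at $T=0$. Vanishing there to order $A$ has codimension $(n-d)A$. Near a point where the order is at most $A$, the ideal $(x_1,\ldots,x_n)$ contains a monic polynomial $h$ of degree $A$, and the major arcs whose denominator is a fixed power of $h$ account for the singularity. The polynomials $h$ form an affine variety of dimension $A$, so by Artin's theorem varying $h$ costs only $A$ cohomological degrees. The net saving is
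\[(n-d)A-A,\]
and we may take $A$ proportional to $e$.

Several ingredients come from earlier work. We describe the major arcs by divisors as in \cite{SawinWaring,HLWaring}, and the cohomological form of the circle method is due to Browning and Sawin \cite{BS}. Lefschetz arguments for counting points on singular complete intersections go back to Hooley and Katz \cite{Hooley}, and Sawin \cite{SawinShort} applied them to polynomials with prescribed leading coefficients. The contracting action on based maps is familiar from zastava spaces \cite{FM}. Our use of Newton's method resembles Drinfeld's proof of the Grinberg--Kazhdan theorem \cite{Drinfeld}. That non-free curves have large codimension unless they come from accumulating varieties is due to Lehmann, Riedl, and Tanimoto \cite{LRT} in characteristic zero. We prove directly the affine version in characteristic $p$ that we need. The new step is the treatment of the minor arcs in Section \ref{sec:minor}.

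Section \ref{sec:circle} evaluates the major arcs and states the required vanishing theorem. Section \ref{sec:curves} bounds the dimension of the space of non-free curves through a general point. Section \ref{sec:minor} proves the vanishing theorem, and Section \ref{sec:end} deduces Theorem \ref{thm:main} and Proposition \ref{prop:sharp}.

\section{The circle method reduction}\label{sec:circle}

Until the proof of Proposition \ref{prop:sharp}, assume that $d\ge3$ and $r=n-d\ge2$. Constants depend only on $d$ and $n$ unless stated otherwise, and $C$ may change from line to line. We assume that $p$ is large and write $k=\overline\F_q$. Sheaves are $l$-adic with $l\ne p$, and all functors are derived. We omit Tate twists when only cohomological degrees matter. A complex \emph{has degree at most $m$} if its cohomology vanishes in degrees greater than $m$.

Put $c=n(d-2)+1$. The partial derivatives of $F$ form a regular sequence, so
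\begin{equation}\label{eq:null}
(x_1,\ldots,x_n)^c\subset(\partial_1F,\ldots,\partial_nF).
\end{equation}
Let $\ep>0$ be a sufficiently small constant, let $e$ be sufficiently large, and set
\[\kappa=\lfloor\ep e\rfloor\quad\text{and}\quad A=(n+4)\kappa.\]
The auxiliary divisors on $\P^1$ below have degree $O(\kappa)$, so restriction of sections to them is always surjective.

We first count solutions in a single residue class. Fix a closed point $\pi$ of degree $\kappa$ with $f\rvert_\pi\ne0$, and fix $\xi\in H^0(\pi,\O(e\infty))^n$ with $F(\xi)=f\rvert_\pi$. Consider the affine spaces
\[V=\{x\in P_e^n\colon x\rvert_\pi=\xi\}\quad\text{and}\quad Q=H^0(\P^1,\O(de\infty-\pi)),\]
of dimensions $\nu=n(e+1-\kappa)$ and $\mu=de+1-\kappa$. Note that
\begin{equation}\label{eq:numu}
\nu-\mu=re-(n-1)(\kappa-1).
\end{equation}
Define $w\colon V\to Q$ by $w(x)=F(x)-f$. Let $\mathcal L_\psi$ be the Artin--Schreier sheaf of a non-trivial additive character. For a locally closed $S\subset Q^\vee$, put
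\[I(S)=R\Gamma_c\bigl((V\times S)_k,\mathcal L_\psi(\alpha(w(x)))\bigr).\]
When $S$ is defined over $\F_q$, write $\Tr I(S)$ for the trace of Frobenius. The number of solutions of $F(x)=f$ in $V(\F_q)$ is $q^{-\mu}\Tr I(Q^\vee)$.

For an effective divisor $g$ on $\P^1$, let $L_g\subset Q^\vee$ be the space of functionals that factor through restriction to $2cg$. It has dimension $2c\deg g$, and $L_g\cap L_{g'}=L_{\gcd(g,g')}$. Let $L_g^\circ$ be the complement in $L_g$ of the $L_{g'}$ with $g'<g$. For $b\le A+\kappa$, the \emph{major} and \emph{minor arcs} of level $b$ are
\[\M_b=\bigcup_{\deg g=b}L_g\quad\text{and}\quad\m_b=Q^\vee\setminus\M_b.\]
The $L_g$ form a vector bundle over the space $\P^b$ of divisors, and it maps properly to $Q^\vee$. Hence $\M_b$ is closed, and the total space of the $L_g^\circ$ maps to $\M_b\setminus\M_{b-1}$ by a finite bijection.

The following is the main estimate of the paper. The form $G$ in it is the one supplied by Proposition \ref{prop:free}.

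\begin{prop}\label{prop:minor}
If $G(\xi)\ne0$, then $I(\m_\kappa)$ has degree at most $2\nu-2\kappa$.
\end{prop}

The major arcs reduce to a standard local computation.

\begin{lem}\label{lem:major}
Let $b\le A+\kappa$.
\begin{enumerate}
\item[(i)] $I(\M_b\setminus\M_{b-1})$ has degree at most $2\nu-2b$. If $\deg g=b$, then $I(L_g)$ has degree at most $2\nu$.
\item[(ii)] We have $\ell_v(f)=1+O(q_v^{-3/2})$ for every $v$, and
\[q^{-\nu}\Tr I(\M_b)=\prod_{v\ne\pi}\ell_v(f)+O(q^{-b/4}).\]
\end{enumerate}
\end{lem}

\begin{proof}
Write $g=\sum j_\tau[\tau]$ over $k$. The jets of $x$ at distinct points vary independently, so $I(L_g^\circ)[2\nu]$ is the tensor product of the complexes $J(\tau,j_\tau)$, where $J(\tau,j)=I(L^\circ_{j[\tau]})[2\nu]$. Let $j\ge1$.

If $\tau$ lies over $\pi$, then $\nabla F(\xi(\tau))\ne0$. Solving for one coefficient at a time shows that $x\mapsto w\rvert_{2cj[\tau]}$ is a trivial fibration in affine spaces. Hence $J(\tau,j)=0$.

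Otherwise, let $t$ be a local parameter at $\tau$. Stratify $L^\circ_{j[\tau]}$ by the order $m$ of $\alpha$, the least integer such that $\alpha$ kills the multiples of $t^m$. The stratum of order $m$ has dimension $m$, and $2c(j-1)<m\le2cj$. Put
\[S_\alpha=R\Gamma_c\bigl((k[t]/t^m)^n,\mathcal L_\psi(\alpha(F(x)))\bigr)[2nm].\]
If $m=1$, this is concentrated in degree $-n$ by \cite[\S8]{WeilI}. If $m\ge2$, the phase is affine in the coefficient of $t^{m-1}$ in $x$, with linear part a non-zero multiple of $\nabla F(x(\tau))$. So only the locus $x(\tau)=0$ contributes. Substituting $x=tx'$ lowers the order by $d$ and the cohomological degree by $2n$. Write $m=da+i$ with $1\le i\le d$. By induction, $S_\alpha$ has degree at most $-2na-n$ if $i=1$, and at most $-2n(a+1)$ otherwise. The contribution of the stratum therefore has degree at most
\begin{equation}\label{eq:local}
\max\bigl(-2ra-(n-2),\,-2r(a+1)\bigr)\le-3(a+1)\le-3j.
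\end{equation}

Suppose in addition that $f(\tau)\ne0$. For $m\ge2$, the value $\alpha(1)$ is a free coordinate on the stratum. Its coefficient in the phase is $-f(\tau)$ when $x(\tau)=0$, so the stratum contributes nothing. For $m=1$, the $S_\alpha$ form a local system on $\Gm$ in degree $-n$. It is tame, because the substitution $\alpha=\beta^d$ makes it constant. Its twist by $\mathcal L_\psi(-\alpha f(\tau))$ thus has no $H^2_c$. So $J(\tau,j)=0$ for $j\ge2$, and $J(\tau,1)$ has degree at most $1-n\le-4$.

It follows that only divisors $g=g_0+g_1$ contribute, where $g_0$ is supported on the zeros of $f$ and $g_1$ is reduced and avoids them. There are finitely many choices of $g_0$. If $\deg g_1=b_1$, such a family has dimension $b_1$ and contributes in degree at most
\[2\nu-3(b-b_1)-4b_1+2b_1\le2\nu-2b.\]
Since $L_g$ is the disjoint union of the $L^\circ_{g'}$ with $g'\le g$, the second claim in (i) also follows.

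For a closed point $v$, let $\ell_{v,j}$ be the term $m=2cj$ in the limit defining $\ell_v(f)$, and put $\lambda(j[v])=\ell_{v,j}-\ell_{v,j-1}$. The computation leading to \eqref{eq:local}, applied to the exponential sums themselves with Deligne's bound for $m=1$, gives $\lambda(j[v])\ll q_v^{-3j/2}$. This proves the estimate for $\ell_v(f)$. Extend $\lambda$ multiplicatively. By orthogonality, $q^{-\nu}\Tr I(\M_b)$ is the sum of $\lambda(g)$ over the divisors $g$ of degree at most $b$ that avoid $\pi$. Since
\[\sum_g|\lambda(g)|q^{(\deg g)/4}\le\prod_v\bigl(1+O(q_v^{-5/4})\bigr)=O(1),\]
we obtain (ii).
\end{proof}

\begin{prop}\label{prop:class}
If $I(\m_\kappa)$ has degree at most $2\nu-2\kappa$, then
\[\#\{x\in V(\F_q)\colon F(x)=f\}=q^{\nu-\mu}\Bigl(\prod_{v\ne\pi}\ell_v(f)+O(C^eq^{-\kappa/4})\Bigr).\]
\end{prop}

\begin{proof}
Let $Z=w^{-1}(0)$, and let $\Sigma_b\subset V\times\P^b$ consist of the pairs $(x,g)$ with $w(x)\rvert_{2cg}=0$. Orthogonality gives
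\[q^{2cb}\#\Sigma_b(\F_q)=\sum_{j\le b}\#\P^{b-j}(\F_q)\Tr I(\M_j\setminus\M_{j-1}).\]
Consequently,
\begin{equation}\label{eq:three}
\Tr I(\m_\kappa)=q^\mu\#Z(\F_q)-q^{2c\kappa}\#\Sigma_\kappa(\F_q)+q^{2c(\kappa-1)+1}\#\Sigma_{\kappa-1}(\F_q),
\end{equation}
and likewise over every extension $\F_{q^j}$.

By \cite[Theorem 12]{Katz}, a subscheme of $\A^m$ cut out by $m'$ equations of degree at most $B$ has total compactly supported Betti number at most $3(B+2)^{m+m'}$. This applies to $Z$. It applies to $\Sigma_b$ after we split $\P^b$ into $b+1$ affine spaces and write $w=g^{2c}w'$, with the coefficients of $w'$ as new variables. In each case $m,m'=O(e)$ and $B=O(1)$.

Thus the trace \eqref{eq:three} over $\F_{q^j}$ is a signed sum of the $j$th powers of at most $C^e$ numbers. By the hypothesis and Deligne's theorem on weights \cite{WeilII}, it is also a signed sum of $j$th powers of numbers of absolute value at most $q^{\nu-\kappa}$. The two expressions agree after cancelling equal terms, so $|\Tr I(\m_\kappa)|\le C^eq^{\nu-\kappa}$. Now apply Lemma \ref{lem:major}(ii).
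\end{proof}

\section{Curves through a general point}\label{sec:curves}

Let $X\subset\A^n$ be the hypersurface $F=1$. For a point $y$ of $X$ over an algebraically closed field, let $Z_e(y)$ be the variety of polynomial maps $x\colon\A^1\to X$ of degree at most $e$ with $x(0)=y$. We write $u$ for the coordinate on $\A^1$. If $x$ has degree exactly $e$, then
\[T_x=\ker\bigl(\nabla F(x)\colon\O(e)^n\to\O(de)\bigr)\]
is a vector bundle on $\P^1$ of rank $n-1$ and degree $re$. Call $x$ \emph{$j$-free} if $H^1(T_x(-j))=0$. The tangent space of $Z_e(y)$ at $x$ is $H^0(T_x(-1))$, so the $1$-free curves of degree $e$ form a set of dimension at most $re$.

\begin{prop}\label{prop:free}
There are $\delta,C>0$ such that, for $p>C$, there is a non-zero form $G$ over $\F_q$ of degree at most $C$ with the following property. If $y\in X(k)$ and $G(y)\ne0$, then for every $e\ge1$ the curves of degree $e$ in $Z_e(y)$ that are not $\lceil\delta e\rceil$-free form a set of dimension at most $(r-\delta)e+C$.
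\end{prop}

The proof has three steps. A large family of such curves contains a large subfamily lying in a proper subvariety of $X$. This subvariety may be taken to have bounded degree. Finally, a subvariety of bounded degree through a general point carries fewer curves than $X$ does. We begin with the last step.

\subsection{Subvarieties of bounded degree}

By a \emph{log resolution} of a subvariety $Y\subset X$ we mean a birational morphism from a smooth projective variety $\tY$ onto the closure of $Y$ in $\P^n$, such that the reduced preimage $D$ of the hyperplane at infinity has simple normal crossings. Write $H$ for the pullback of the hyperplane class.

\begin{lem}\label{lem:big}
In characteristic zero, let $Y$ be the geometric generic member of a family of subvarieties that dominates $X$, with $0<\dim Y<n-1$. Then $K_{\tY}+D+rH$ is big on every log resolution.
\end{lem}

\begin{proof}
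The closure $\overline X\subset\P^n$ is smooth and transverse to the hyperplane at infinity. Its logarithmic cotangent bundle $\Omega$ fits into
\begin{equation}\label{eq:log}
0\to\O(-d)\to\O(-1)^n\to\Omega\to0.
\end{equation}
Extend the resolution over the family. Restricted to $\tY$, the logarithmic tangent bundle of the total space is an extension of a trivial bundle by $T_{\tY}(-\log D)$. It maps to the pullback of $\Omega^\vee$, and this map is generically surjective. We can therefore choose a subextension
\[0\to T_{\tY}(-\log D)\to E\to\O^{\,n-1-\dim Y}\to0\]
for which $E\to\Omega^\vee\rvert_{\tY}$ is generically an isomorphism. Its determinant vanishes on an effective divisor $R\sim K_{\tY}+D+rH$. A coordinate projection $E\to\O$ gives a nowhere vanishing section $\eta$ of the pullback of $\Omega$ to $\tY\setminus R$.

Suppose that $R$ is not big. Let $\Delta=D+H_1+\cdots+H_r$, where the $H_i$ are general hyperplane sections. Since $D$ is the support of a hyperplane section, $\Delta$ is $\Q$-linearly equivalent to a big klt boundary. By \cite[Theorem 1.2 and Corollary 3.9.2]{BCHM}, there is a $(K_{\tY}+\Delta)$-negative birational contraction $\tY\dashrightarrow Y'$, with $Y'$ $\Q$-factorial, such that $K_{Y'}+\Delta'$ is semiample. Here primes denote pushforwards. The pair $(Y',\Delta')$ is log canonical, and $Y'$ agrees with an open subset of $\tY$ outside codimension two.

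The map $Y'\dashrightarrow\overline X$ is defined outside codimension three. Indeed, its indeterminacy locus lies in each of $D'$, $H_1'$, and $H_2'$. But at most two branches of the reduced boundary pass through a point of a log canonical surface \cite[Theorem 4.15]{KM}.

Let $Y''$ be a general fiber of the morphism defined by $K_{Y'}+\Delta'$. It has positive dimension and is disjoint from $R'$. It is not a curve, since on such a curve $K_{Y'}$, $D'$, and $H'$ would have degrees at least $-2$, $1$, and $1$, and $-2+1+r>0$. Let $S\subset Y''$ be a general complete intersection surface. It is normal, and it maps to $\overline X$ by a morphism with two-dimensional image. The section $\eta$ is defined on $S$ away from finitely many points, so it extends to a non-zero element of $H^0(S,\Omega)$. On the other hand, $H^0(S,\O(-1))=0$, and $H^1(S,\O(-d))=0$ by Mumford's vanishing theorem for big semiample line bundles on normal surfaces \cite{Mumford}. This contradicts \eqref{eq:log}.
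\end{proof}

\begin{lem}\label{lem:spread}
For each $B$ there are $\ep',C>0$, depending on $d$, $n$, and $B$, with the following property. If $p>C$, there is a non-zero form $G$ over $\F_q$ of degree at most $C$ such that, over any algebraically closed extension, every subvariety $Y\subsetneq X$ of positive dimension and degree at most $B$ either lies in $G=0$ or has a log resolution on which $K_{\tY}+D+(r-\ep')H$ is $\Q$-linearly equivalent to an effective divisor.
\end{lem}

\begin{proof}
The pairs $(F,Y)$ are parametrized by a scheme of finite type over $\mathbb Z$. We use Noetherian induction on the scheme of forms $F$. Discarding finitely many characteristics, it suffices to treat a dense open subset of an integral subscheme whose generic point has characteristic zero.

Over that generic point, a second Noetherian induction divides the parameter space for $Y$ into finitely many integral pieces of two kinds. The members of a piece of the first kind sweep out a proper closed subset of $X$. A piece of the second kind carries a simultaneous log resolution and, by Lemma \ref{lem:big}, a section of $m(K_{\tY}+D+rH)-H$ for some $m\ge1$ that is non-zero on each member. Since $X\to\P^{n-1}$ is quasi-finite, one non-zero form $G$ vanishes on all members of the first kind. These finitely many data spread out over a dense open subset.
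\end{proof}

\subsection{Controlling inseparability}

We will use B\'ezout's inequality in the following form. A component of a subscheme of $\A^m$ defined by equations of degree at most $B$ has degree at most $B^m$, and so does the closure of its image under a linear map.

\begin{lem}\label{lem:insep}
Let $W\subset\A^m$ be a variety over an algebraically closed field of characteristic $p$, and let $\lambda$ be a linear map on $\A^m$. At a general point of $W$, the differential of $\lambda\rvert_W$ has rank at least $\dim\lambda(W)-\log_p\deg W$.
\end{lem}

\begin{proof}
Choose $\dim\lambda(W)$ coordinates of $\lambda$ that are algebraically independent on $W$. Complete them by coordinates of $\A^m$ to a transcendence basis. The resulting map $W\to\A^{\dim W}$ has degree at most $\deg W$. If its differential has generic corank $j$, then its degree is at least $p^j$. Thus $j\le\log_p\deg W$, and the claim follows.
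\end{proof}

\subsection{Families that sweep out a proper subvariety}

Say that an irreducible family $W\subset Z_e(y)$ has \emph{span} $\sigma$ if the graphs of its members sweep out a subvariety of $\A^1\times X$ of dimension $\sigma+1$. Let $\operatorname{ev}_m\colon W\to X^m$ be evaluation at independent generic points $u_1,\ldots,u_m$. We use the following observation.

\begin{quote}
$(*)$ If $\dim\operatorname{ev}_m(W)<m\sigma$, then, after extending the ground field, $W$ contains a family of span at most $\sigma-1$ and codimension at most $mn$.
\end{quote}

Indeed, $\dim\operatorname{ev}_{i+1}(W)-\dim\operatorname{ev}_i(W)<\sigma$ for some $i<m$, and we take a component of the geometric generic fiber of $\operatorname{ev}_i$.

\begin{lem}\label{lem:span}
For $0\le\sigma\le n-2$, there are $0<\ep_\sigma\le1$ and $C$ such that, for $p>C$, there is a non-zero form $G_\sigma$ over $\F_q$ of degree at most $C$ with the following property. Over any algebraically closed extension, if $G_\sigma(y)\ne0$ and $W\subset Z_e(y)$ has span at most $\sigma$, then
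\[\dim W\le(r-\ep_\sigma)e+C.\]
\end{lem}

\begin{proof}
For $\sigma=0$, the family is a point. We proceed by induction and take $G_\sigma$ divisible by $G_{\sigma-1}$.

First we pass to a subvariety of $X$. Let $\mathcal Y\subset\A^1\times X$ be swept out by the graphs. The closure of $\{(x(su),s)\colon x\in W,\ s\ne0\}$ is irreducible and contains $(y,0)$. Its fiber over $s=0$ therefore has dimension $\dim W$. That fiber consists of curves in the fiber of $\mathcal Y$ over $0$, which has dimension at most $\sigma$. So we may assume that $W$ sweeps out a subvariety $Y\subset X$ through $y$ with $\dim Y\le\sigma$. Enlarging $W$, we may also assume that it is a component of the variety of all members of $Z_e(y)$ lying in $Y$.

Put $j=\lceil\ep_{\sigma-1}e/(2n)\rceil$. If $\dim\operatorname{ev}_{j+1}(W)<(j+1)\sigma$, then $(*)$ and the induction hypothesis give $\dim W\le(r-\ep_{\sigma-1}/2)e+C$. We may thus assume that $\dim Y=\sigma$ and that $W\to Y^{j+1}$ is dominant.

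Next we bound $\deg Y$, by the argument used to bound the degrees of Fano manifolds \cite{KMM}. For general $y_1,\ldots,y_j\in Y$, the graphs through the points $(u_i,y_i)$ are dense in $\A^1\times Y$. Consider a function on $\A^1\times Y$ of degree at most $me$ in $u$ and at most $m$ in $x$. Its restriction to each graph has degree at most $2me$. So it is zero if it vanishes to order greater than $2me/j$ at every $(u_i,y_i)$. Counting dimensions and letting $m\to\infty$ gives
\[\frac{e\deg Y}{\sigma!}\le\frac{j(2e/j)^{\sigma+1}}{(\sigma+1)!}.\]
Hence $\deg Y\le B$, where $B=\max(d,2(4n/\ep_{\sigma-1})^n)$.

It follows that $Y$ is cut out by equations of degree at most $B$, so $\deg W\le B^{n(e+1)}$. For large $p$ we have $\log_p\deg W<j$. By Lemma \ref{lem:insep}, the differential of $\operatorname{ev}_{j+1}$ has rank greater than $(j+1)(\sigma-1)$. Thus evaluation at one of the $u_i$ has differential of rank $\sigma$.

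Take $G_\sigma$ to be divisible by the form in Lemma \ref{lem:spread}, and use the log resolution provided there. The generic member of $W$ lifts to $\widetilde x\colon\P^1\to\tY$, which meets $D$ only at $\infty$. Applying derivations of the function field of $W$ to $\widetilde x$ gives $\dim W$ independent sections of $\widetilde x^*T_{\tY}$. They are logarithmic along $D$, because a local equation of a component of $D$ pulls back to a unit times a power of $1/u$. By the previous paragraph they generate at the generic point. Hence $\widetilde x^*T_{\tY}(-\log D)$ has no negative summand, and
\[\dim W\le-(K_{\tY}+D)\cdot\widetilde x+\sigma\le(r-\ep')e+\sigma.\]
The last step uses that $\widetilde x$ passes through the generic point of $\tY$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:free}]
Take $G=G_{n-2}$, $\delta=\ep_{n-2}/(2n+1)$, and $j=\lceil\delta e\rceil$. Let $W$ be the closure of a component of the set in question. A curve $x$ of degree $e$ fails to be $j$-free exactly when some non-zero functional on $P_{de-j}$ kills $\nabla F(x)\cdot P_{e-j}^n$. The pairs consisting of $x$ and such a functional form an open subset of a scheme defined by equations of degree at most $d$ in $O(e)$ variables. Hence $\deg W\le C^e$, and $\log_p\deg W<j$ for large $p$.

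For general $x\in W$, the bundle $T_x$ has a summand of degree at most $j-2$. So the evaluation of $H^0(T_x)$ at $2j$ points has rank at most $2j(n-1)-j$. By Lemma \ref{lem:insep}, $\dim\operatorname{ev}_{2j}(W)<2j(n-1)$. Now $(*)$ and Lemma \ref{lem:span} give
\[\dim W\le2jn+(r-\ep_{n-2})e+C\le(r-\delta)e+C+2n.\qedhere\]
\end{proof}

\section{The cohomology of the minor arcs}\label{sec:minor}

This section proves Proposition \ref{prop:minor}. We work over $k$ and put $b=A+\kappa$. By Lemma \ref{lem:major}, the map $I(\m_b)\to I(\m_\kappa)$ is surjective on cohomology in high degrees. We will show that it is also zero there.

We use the following standard facts, where $\pD^{\le a}$ refers to the middle perversity.
\begin{enumerate}
\item[(F1)] Let $\Gm$ act with positive weights on a vector bundle $\rho\colon E\to Y$ with zero section $i_0$. Then $i_0^!\K\cong\rho_!\K$ for every equivariant complex $\K$. This is the contraction lemma \cite{Braden,Richarz}.
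\item[(F2)] If $\rho$ is affine, then $\rho_*$ preserves $\pD^{\le a}$. This is Artin's theorem \cite[Th\'eor\`eme 4.1.1]{BBD}. Hence, if a closed immersion $i$ is cut out by $m$ equations, then $i^!$ sends $\pD^{\le a}$ to $\pD^{\le a+m}$.
\item[(F3)] If $\K\in\pD^{\le a}$ and $\mathcal B$ is a closed subset, then $R\Gamma_c(\mathcal B,\K)$ has degree at most $a+\dim\mathcal B$.
\item[(F4)] Let $S\subset E^\vee$ be a locally closed cone that misses the zero section, and let $\mathcal F$ be the Fourier transform of its constant sheaf, extended by zero. Then $i_0^!(\rho^*\mathcal C\otimes\mathcal F)=0$ for every complex $\mathcal C$ on $Y$. This follows from (F1), since $\rho_!\mathcal F=0$.
\end{enumerate}

\subsection{Degenerating the equation}

Choose a coordinate $t$ on $\P^1_k$ for which one point of $\pi$ is $\infty$. Let $\varpi$ be the monic polynomial of degree $\kappa-1$ vanishing at the other points. Every $x\in V$ has the same coefficient $y$ of $t^e$. After rescaling, we may assume that $F(y)=1$, so that $f$ is monic of degree $de$. We have $G(y)\ne0$, and we may assume that $y_1\ne0$. Fix $x^\circ\in V$. Then $V=x^\circ+\varpi P_{e-\kappa}^n$, and division by $\varpi$ identifies $Q$ with $P_{de-\kappa}$.

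For a polynomial $g$ of degree $m$, write $g_s(t)=s^mg(t/s)$. On $\hV=P_{e-\kappa}^n\times\A^1$, with coordinates $(z,s)$, put
\[x=s^ex^\circ(t/s)+\varpi_sz\quad\text{and}\quad w=\frac{F(x)-f_s}{\varpi_s}\in Q.\]
The quotient is a polynomial in $z$, $s$, and $t$, because $\varpi_s$ is monic and divides the numerator for $s\ne0$. At $s=1$ we recover the map $w\colon V\to Q$.

Give $s$ weight $1$. Give the coefficients of $t^j$ in $z$ and in $w$ the weights $e-\kappa+1-j$ and $de-\kappa+1-j$. These weights are positive, and $w$ is equivariant. The dual action on $Q^\vee$ preserves each $\M_j$, since up to a scalar it comes from rescaling $t$.

For a variety $Y$ over $\hV$ and a locally closed $S\subset Y\times Q^\vee$, let $\K(S)$ be the pushforward with compact supports to $Y$ of the sheaf $\mathcal L_\psi(\alpha(w))$ on $S\cap\{s\ne0\}$. For $S\subset Q^\vee$, we abbreviate $\K(\hV\times S)$ to $\K(S)$. Let
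\[i\colon\hZ=\{w=0\}\to\hV\]
be the inclusion, and use the same letter for its base changes. The group action trivializes the family over $s\ne0$. Applying (F1) to $\K(\m_j)$ and to $i_*i^!\K(\m_j)$, we obtain
\begin{equation}\label{eq:contract}
R\Gamma_c(\hZ,i^!\K(\m_j))\cong R\Gamma_c(\hV,\K(\m_j))\cong I(\m_j)\otimes R\Gamma_c(\Gm),
\end{equation}
compatibly with the inclusions between the $\m_j$.

\subsection{The bad locus}

Put $m_0=e-\kappa-3cA$. Let $U\subset\hV$ be the invariant open set on which
\begin{enumerate}
\item[(a)] the map $P_{e-1}^n\to P_{2e-1}/P_{A-1}$ given by $\beta\mapsto\beta\cdot x$ is surjective, and
\item[(b)] the map $P_{m_0}^n\to P_{m_0+(d-1)e}$ given by $\eta\mapsto\eta\cdot\nabla F(x)$ has corank at most $cA$.
\end{enumerate}
Let $\mathcal B=\hZ\setminus U$.

\begin{lem}\label{lem:bad}
We have $\dim\hZ\le re+1$ and $\dim\mathcal B\le r(e-A)+1$.
\end{lem}

\begin{proof}
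Both sets are closed and invariant, so each of their components contains the origin. It is therefore enough to bound their fibers over $s=0$ by $re$ and $r(e-A)$. In this fiber $F(x)=t^{de}$, so $x^*(u)=u^ex(1/u)$ belongs to $Z_e(y)$. If $x^*$ has degree $e-a$, then the greatest common divisor of the $x_i$ is $t^a$.

By Proposition \ref{prop:free}, the points for which $x^*$ is not $\lceil\delta(e-a)\rceil$-free form a set of dimension at most $(r-\delta)e+C\le r(e-A)$. Here we use that $\ep$ is small and $e$ is large. For each $a$, the remaining points form a set of dimension at most $r(e-a)$. It now suffices to show that they lie in $U$ when $a\le A$.

Division with remainder by $x_1$ shows that the polynomials $\beta\cdot x$ are exactly the multiples of $t^a$ in $P_{2e-1}$. This gives (a). Since $\delta(e-a)\ge\kappa+3cA$, freeness shows that the image in (b) consists of all multiples of $t^{(d-1)a}$. Its corank is $(d-1)a\le cA$.
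\end{proof}

\subsection{The cost of a moving modulus}

\begin{lem}\label{lem:perverse}
The complex $i^!\K(\m_b)$ lies in $\pD^{\le\nu+\mu+b+2}$.
\end{lem}

\begin{proof}
The complex $\K(Q^\vee)$ is a sheaf supported on $\hZ$, placed in degree $2\mu$. By Lemma \ref{lem:bad} and \eqref{eq:numu}, it lies in $\pD^{\le\nu+\mu+n\kappa+1}$, and $n\kappa\le b$. It therefore suffices to prove that
\begin{equation}\label{eq:majorperv}
i^!\K(\M_b)\in\pD^{\le\nu+\mu+b+1}.
\end{equation}
Regard $\A^b\subset\P^b$ as the space of monic polynomials $h$ of degree $b$, and let $\rho\colon\hV\times\A^b\to\hV$ be the projection. Let $\mathcal A\subset\hV\times\A^b\times\M_b$ be the closed set where $\alpha\in L_{\divisor h}$.

The complex $\K(\mathcal A)$ is the constant sheaf on $\{s\ne0,\ h^{2c}\mid w\}$, placed in degree $4cb$. By the bound for $I(L_g)$ in Lemma \ref{lem:major}(i), this set has dimension at most $1+b+\nu-2cb$. Inside $\{h^{2c}\mid w\}$, the subset $\hZ\times\A^b$ is cut out by the $\mu-2cb$ coefficients of $w/h^{2c}$. Since $\rho$ is affine, (F2) gives
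\[i^!\rho_*\K(\mathcal A)=\rho_*i^!\K(\mathcal A)\in\pD^{\le\nu+\mu+b+1}.\]
Restriction to $\mathcal A$ defines a map $\K(\M_b)\to\rho_*\K(\mathcal A)$. We claim that it becomes an isomorphism after applying $i^!$. This will prove \eqref{eq:majorperv}.

We may check the claim over each stratum $\M_j\setminus\M_{j-1}$. Let $\mathcal P$ be the complex $\K(\{\alpha\in L_g^\circ\})$ on $\hV\times\P^j$. The corresponding piece of $\K(\M_b)$ is the pushforward of $\mathcal P$ to $\hV$. A functional in $L_g^\circ$ lies in $L_{\divisor h}$ exactly when $g\le\divisor h$. The multiplication map $\A^j\times\A^{b-j}\to\A^b$ is finite, and $\A^{b-j}$ is acyclic. So the corresponding piece of $\rho_*\K(\mathcal A)$ is the pushforward of the restriction of $\mathcal P$ to $\hV\times\A^j$, and the map between the pieces is restriction. It is thus enough to show that $i^!\mathcal P$ vanishes near every point at which $g$ contains $\infty$.

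\'Etale locally near such a point, write $g=g_1+g_2$, where $g_1$ is finite, $g_2$ is a non-zero divisor near $\infty$, and the two are disjoint. Then $L_g^\circ=L_{g_1}^\circ\times L_{g_2}^\circ$. Consider the map
\[(z,s,g_1,g_2)\mapsto\bigl(s,g_1,g_2,\ z\rvert_{2cg_1},\ w\rvert_{2cg_2}\bigr).\]
It is smooth near our point, because the differential of $w$ in $z$ is multiplication by $\nabla F(x)$, and $\nabla F(y)\ne0$. Its target is a vector bundle with fiber coordinate $w\rvert_{2cg_2}$. The value $w\rvert_{2cg_1}$ is determined by the coordinates on the base. Hence $\mathcal P$ is the pullback of a complex of the form in (F4), with $S$ given by the $L^\circ_{g_2}$. Its $!$-restriction to $\{w\rvert_{2cg_2}=0\}$ therefore vanishes. This set contains $\{w=0\}$, so $i^!\mathcal P$ vanishes as well.
\end{proof}

\subsection{A vanishing map on the good locus}

\begin{lem}\label{lem:zero}
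The map $i^!\K(\m_b)\to i^!\K(\m_\kappa)$ is zero on $\hZ\cap U$.
\end{lem}

\begin{proof}
Let
\[\widetilde U=\{(z,s,\beta)\in U\times P_{e-1}^n\colon h=\beta\cdot x\text{ is monic of degree }A\},\]
and let $\widetilde Z\subset\widetilde U$ be the locus $w=0$. By (a), $\widetilde U\to U$ is a bundle of affine spaces. Pullback along it is fully faithful and commutes with $i^!$, so we may work on $\widetilde U$.

Let $\mathfrak n\subset\widetilde U\times Q^\vee$ be the open set where $\alpha$ lies in no $L_{g+\divisor h}$ with $\deg g=\kappa$. Then
\[\widetilde U\times\m_b\subset\mathfrak n\subset\widetilde U\times\m_\kappa,\]
so it suffices to prove that $i^!\K(\mathfrak n)=0$.

Put $Q'=P_{de-\kappa-2cA}$. The condition defining $\mathfrak n$ says that the functional $w'\mapsto\alpha(h^{2c}w')$ lies in a fixed open cone in $Q'^\vee$ that misses the origin. Let $\mathcal F$ be the Fourier transform of this cone. Up to a shift, $\K(\mathfrak n)$ is the pushforward to $\widetilde U$ of the pullback of $\mathcal F$ to
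\[\Sigma=\{(\omega,w')\in\widetilde U\times Q'\colon w(\omega)=h(\omega)^{2c}w'\},\]
extended by zero from $s\ne0$. The projection $\Sigma\to\widetilde U$ is a closed immersion, and $\widetilde Z$ is the locus $w'=0$ in $\Sigma$. We will show that, near each $\omega_0\in\widetilde Z$, the scheme $\Sigma$ is \'etale locally isomorphic to $\widetilde Z\times Q'$, compatibly with $s$ and $w'$. The lemma then follows from (F4).

First we solve the linearized equation. By \eqref{eq:null}, we have $h^c=\gamma\cdot\nabla F(x)$ for a vector $\gamma$ of polynomials in $t$ whose coefficients are regular on $\widetilde U$. For $a\in P_{cA-1}$ and $\eta_1\in P^n_{e-\kappa-2cA}$, put
\[\eta=(a\gamma\bmod h^c)+h^c\eta_1\in P^n_{e-\kappa-cA}.\]
Then $\eta\cdot\nabla F(x)=h^c\chi$ with $\chi\in Q'$, and $\chi\equiv a$ modulo the entries of $\nabla F(x)$.

The linear map $(a,\eta_1)\mapsto\chi$ is surjective at $\omega_0$. To see this, let $g_0$ be the greatest common divisor of the entries of $\nabla F(x)$ there. It divides $h^c$, so the polynomials $a$ give every residue modulo $g_0$. Let $E\subset\O^n$ be the kernel bundle of $\nabla F(x)/g_0$. By (b), we have $h^1(E(m_0))\le cA$, and hence $h^1(E(m_0+cA))=0$. Thus the vectors $\eta_1$ give every multiple of $g_0$ in $Q'$. Choosing a right inverse near $\omega_0$, we obtain linear maps $\Lambda_\omega\colon Q'\to P^n_{e-\kappa-cA}$, regular in $\omega$, such that
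\[\Lambda_\omega(\chi)\cdot\nabla F(x)=h^c\chi.\]

Now put $z^+=z+h^c\Lambda_\omega(\chi)$, so that $x^+=x+\varpi_sh^c\Lambda_\omega(\chi)$. Taylor expansion gives
\begin{equation}\label{eq:newton}
w(z^+,s)=w(z,s)+h^{2c}\vartheta(\omega,\chi),\qquad\vartheta(\omega,\chi)=\chi+O(\chi^2)\in Q'.
\end{equation}
We can adjust $\beta$ so that $h$ does not change. We have $\beta\cdot x^+=\phi h$, where
\[\phi=1+\varpi_sh^{c-1}\beta\cdot\Lambda_\omega(\chi).\]
The polynomial $x_1^+$ has degree $e$ and leading coefficient $y_1$, so $\phi$ is invertible modulo $x_1^+$ near $\chi=0$. For $j\ge2$, let $\beta_j^+\in P_{e-1}$ be the remainder of $\phi^{-1}\beta_j$ modulo $x_1^+$. There is then a unique $\beta_1^+\in P_{e-1}$ with $\beta^+\cdot x^+=h$. The point $\omega^+=(z^+,s,\beta^+)$ lies in $\widetilde U$ and depends regularly on $(\omega,\chi)$ near $(\omega_0,0)$. It equals $\omega$ when $\chi=0$.

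Consider the two maps to $\widetilde U\times Q'$ given by
\[(\omega,\chi)\mapsto(\omega^+,\vartheta(\omega,\chi))\quad\text{and}\quad(\omega,\chi)\mapsto(\omega,\vartheta(\omega,\chi)).\]
Their differentials at $(\omega_0,0)$ are block triangular with identity blocks on the diagonal, so both are \'etale there. By \eqref{eq:newton}, the preimage of $\Sigma$ under the first equals the preimage of $\widetilde Z\times Q'$ under the second. Both preserve $s$, and both pull $w'$ back to $\vartheta$. This is the required local isomorphism.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:minor}]
By Lemma \ref{lem:bad}, \eqref{eq:numu}, and $r\ge2$, we have
\[\dim\mathcal B\le\nu-\mu+n\kappa-2A+1.\]
By Lemma \ref{lem:perverse} and (F3), the complex $R\Gamma_c(\mathcal B,i^!\K(\m_b))$ therefore has degree at most
\[2\nu+(n+1)\kappa-A+3=2\nu-3\kappa+3.\]
Let $m>2\nu-2\kappa$. It follows that every class in $H_c^{m+2}(\hZ,i^!\K(\m_b))$ comes from $\hZ\cap U$. By Lemma \ref{lem:zero}, its image in $H_c^{m+2}(\hZ,i^!\K(\m_\kappa))$ is zero. Taking the K\"unneth component of \eqref{eq:contract} that involves $H^2_c(\Gm)$, we find that
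\[H^m(I(\m_b))\to H^m(I(\m_\kappa))\]
is zero. It is also surjective, because $I(\M_b\setminus\M_\kappa)$ has degree at most $2\nu-2\kappa$ by Lemma \ref{lem:major}(i). Hence $H^m(I(\m_\kappa))=0$.
\end{proof}

\section{Completing the proofs}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $G$ from Proposition \ref{prop:free}. The estimate for $\mathfrak S_e(f)$ follows from Lemma \ref{lem:major}(ii).

Let $\Pi$ be the set of closed points of degree $\kappa$ at which $f$ does not vanish. Since $f\ne0$ and $e$ is large, $\#\Pi\gg q^\kappa/\kappa$. For $\pi\in\Pi$, let $N_\pi$ count the $x\in P_e^n$ with $F(x)=f$ and $G(x)\rvert_\pi\ne0$. By the Lang--Weil estimate, the number of $\xi$ with $F(\xi)=f\rvert_\pi$ and $G(\xi)\ne0$ is $q^{\kappa(n-1)}(1+O(q^{-\kappa/2}))$. Apply Propositions \ref{prop:minor} and \ref{prop:class} to each such $\xi$. Using \eqref{eq:numu} and $\ell_\pi(f)=1+O(q^{-3\kappa/2})$, we get
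\[N_\pi=q^{re+n-1}\bigl(\mathfrak S_e(f)+O(C^eq^{-\kappa/4})\bigr).\]
A non-zero $G(x)$ has degree $O(e)$, so it vanishes at $O(1)$ points of $\Pi$. Hence the average of $N_\pi$ over $\Pi$ is $N_e^G(f)(1+O(\kappa q^{-\kappa}))$. This proves \eqref{eq:main} with $\theta=\ep/8$, after enlarging $C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Now $r=1$ and $n\ge4$. For $v\ne\infty$, Hensel's lemma and Weil's estimate for diagonal equations give $\ell_v(1)=1+O(q_v^{(1-n)/2})$. The local computation in Lemma \ref{lem:major} gives $\ell_\infty(1)=1+O(q^{-1})$. Hence $\mathfrak S_e(1)\to1$.

Let $y$ be the geometric generic point of $X$. In characteristic zero, generic smoothness shows that $T_x$ is globally generated for every line $x$ through $y$. So $Z_1(y)$ is smooth of dimension one away from the constant map. It is a cone cut out by equations of degrees $1,\ldots,d$, and so exactly $d!$ lines pass through $y$. The same is then true for large $p$.

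For each such line, with direction $a$, the maps $y+\phi(u)a$ with $\phi\in uP_{e-1}$ form an $e$-dimensional linear subspace of $Z_e(y)$. These subspaces meet only at the constant map. On the other hand, $Z_e(y)$ is cut out by $de$ equations in $(d+1)e$ variables, and $e\ge2$. By Grothendieck's connectedness theorem \cite[Expos\'e XIII, Th\'eor\`eme 2.1]{SGA2}, its punctured spectrum at the constant map is connected. Thus $Z_e(y)$ has a component whose general member does not map into a line. Every component has dimension at least $e$.

Consider the components of $\{x\in P_e^n\colon F(x)=1\}$ over $\overline\F_p$ that dominate $X$ under $x\mapsto x(0)$. By the above, either one of them has dimension greater than $e+d$, or at least two have dimension $e+d$. On each of them, the condition $G(x(0))=0$ defines a proper subvariety of bounded degree. Let $q\to\infty$ through fields over which these components are defined. The Lang--Weil estimate gives $N_e^G(1)\ge(2-o(1))q^{e+d}$, and $e+d=e(n-d)+n-1$.
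\end{proof}

\end{document}
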